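# The first Wien effect in dilute Brownian electrolytes via the free energy balance

Claude

*Autonomous unpublished manuscript*

**Abstract.** The conductivity of a strong electrolyte increases with the applied electric field. The theory of Onsager, Wilson and Kim predicts this nonlinear response to first order in the square root of the concentration. Its known derivations are formal: they discard three-particle correlations or linearise a singular stochastic PDE.

We prove the prediction for Brownian ions with Coulomb interaction in three dimensions, without hydrodynamic interactions. The result holds in the thermodynamic limit, at fixed temperature and ion size, for any neutral mixture and for time-dependent fields of arbitrary strength on the Debye scale. We identify the first correction to the current on every finite time interval. For a constant field, its long-time limit is the Onsager–Wilson relaxation term. The proof shows that an error in the current requires an excess of free energy or dissipation, and that the dynamics cannot create such an excess.

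## 1. Introduction

An ion in an electrolyte is surrounded by a cloud of opposite charge. An applied field deforms the cloud, which then slows the ion down. This *relaxation effect* is part of the conductivity theory of Debye, Hückel and Onsager [7, 18]. A strong field tears the cloud apart, so the conductivity increases and Ohm's law fails. This is the *first Wien effect* [24].

We study it in the standard Brownian model

$$
dX_i=D_i\big(z_iF(t)-\nabla_iH(X)\big)\,dt+\sqrt{2D_i}\,dB_i . \tag{1.1}
$$

Here $z_i$ and $D_i$ are the valence and diffusivity of ion $i$, $F$ is the applied field, and $H$ is the interaction energy. Energies are measured in units of $k_BT$, and lengths in units of the Debye length $\kappa^{-1}$.

The small parameter is $g=4\pi\ell_B\kappa$, where $\ell_B$ is the Bjerrum length. It is proportional to the square root of the concentration. There are of order $1/g$ ions per unit volume, the ions have size of order $g$, and at larger distances their pair energy is $gz_iz_j/(4\pi|x|)$.

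Without interactions the current density would be $\sigma_0F$, with $\sigma_0$ the ideal conductivity. For a $1{:}1$ salt in a constant field, the prediction of [25, 19, 8] is

$$
J=\sigma_0\Big(1-\frac{g}{8\pi}W(|F|)+o(g)\Big)F, \tag{1.2}
$$

where

$$
W(x)=\frac1{2x^3}\Big(x\sqrt{1+x^2}-\arctan\frac{x}{\sqrt{1+x^2}}-\sqrt2\,x+\arctan(\sqrt2\,x)\Big). \tag{1.3}
$$

The function $W$ decreases from Onsager's value $W(0)=(2-\sqrt2)/3$ to zero. To our knowledge, (1.2) has not previously been derived rigorously from a particle system.

**Main Result** (informal version of Theorem 2.1 and Corollary 2.2). *Start (1.1) from independent uniform positions. Let the volume tend to infinity, and then let $g\to0$. The density fluctuations converge to the Gaussian solution of the linearised stochastic Poisson–Nernst–Planck equations, and*

$$
J(t)=\sigma_0F(t)-g\,\bar{\mathsf j}(t)+o(g)\qquad\text{in }L^1(0,T),
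$$

*where $\bar{\mathsf j}$ is computed from this Gaussian field. For a $1{:}1$ salt in a constant field, $\bar{\mathsf j}(t)\to\frac{\sigma_0}{8\pi}W(|F|)F$ as $t\to\infty$.*

Three features of the statement deserve mention.

- The field is not small. The result lies beyond linear response, where the current cannot be read off from an equilibrium variational formula.
- The volume may tend to infinity first, with the full Coulomb tail present.
- The microscopic interaction is fixed and only the concentration tends to zero. Two ions at contact have an energy of order one, which need not be small. No charge symmetry is assumed.

The main new ingredient is Theorem 5.1. The correction to the current is a singular and nonlocal quadratic functional of the fluctuations, so it is not determined by a central limit theorem. Theorem 5.1 bounds the discrepancy by two quantities that the free energy balance controls.

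### 1.1. Related literature

**1.1.1. Conductivity of electrolytes.** Wilson [25] treated symmetric binary salts in strong fields, and Onsager and Kim [19] extended the theory. Both works close the equation for the pair correlations by an approximation. Démery and Dean [8] obtained (1.2) for the Brownian model by linearising the Dean–Kawasaki equation; see their formula (67). This approach has been extended to hydrodynamic interactions [9] and time-dependent fields [2]. These derivations do not estimate the discarded terms.

**1.1.2. Coulomb systems and mean-field fluctuations.** In equilibrium, Debye–Hückel theory was justified by Brydges and Federbush [5] and by Kennedy [14]. Boursier and Leblé [3] prove Gaussian fluctuations on the Debye scale for the planar one-component plasma.

The closest dynamical result that we know is due to Wang and Zhao [22]. They prove a quantitative central limit theorem for repulsive Coulomb particles in three dimensions, with one species and finite total mass. Mean-field limits are proved in [4, 16] for repulsive Coulomb forces and in [17] for signed planar charges. Corrections beyond the mean field are known for smooth forces [1, 6] and square-integrable forces [10]. None of these results gives the correction to the current for three-dimensional Coulomb forces, or covers the thermodynamic limit of (1.1).

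**1.1.3. Tools.** We transfer estimates from a product measure by the entropy inequality, as in [12, 13], and combine entropy with interaction energy, as in [4]. A splitting into a positive definite smooth kernel and a square-integrable remainder is also used in [22].

In Section 8 we remove the linearised drift by evolving test functions backwards, as in Cornalba, Fischer, Ingmanns and Raithel [6, Section 5]; see also [23]. The use of lower bounds on energy and dissipation in a balance law follows Sandier and Serfaty [21]. The estimate in Lemma 7.4 is a Hardy inequality in the spirit of Dyson's lemma [11].

## 2. Main Result

The ions move on the torus $\Lambda=(\mathbb R/L\mathbb Z)^3$. Species $\alpha\in\{1,\dots,m\}$ has valence $z_\alpha$, diffusivity $D_\alpha$ and density $c_\alpha/g$. We write $i\in\alpha$ if ion $i$ belongs to species $\alpha$. The fluctuation fields and the mean current density are

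$$
Y_\alpha=\sqrt{\frac g{c_\alpha}}\Big(\sum_{i\in\alpha}\delta_{X_i}-\frac{c_\alpha}g\Big),\qquad
J=\frac g{|\Lambda|}\,\mathbb E\sum_iz_iD_i\big(z_iF-\nabla_iH\big). \tag{2.1}
$$

Set $D=\operatorname{diag}(D_\alpha)$, $Z=\operatorname{diag}(z_\alpha)$, and

$$
q=(z_\alpha\sqrt{c_\alpha})_\alpha,\qquad \tilde q=DZq,\qquad \sigma_0=\sum_\alpha c_\alpha D_\alpha z_\alpha^2 .
$$

For $k\in\mathbb R^3$, define the $m\times m$ matrix $\Sigma_t(k)$ by

$$
\dot\Sigma=-A\Sigma-\Sigma A^*+2|k|^2D,\qquad \Sigma_0=1,\qquad
A=D\big(|k|^2+\mathrm i(F(t)\cdot k)Z+qq^T\big). \tag{2.2}
$$

We abbreviate $\int_k=(2\pi)^{-3}\int_{\mathbb R^3}dk$. Let $\gamma_t$ be the law of the centred Gaussian field with covariance kernel $\int_ke^{\mathrm ik\cdot(x-y)}\Sigma_t(k)$, and put

$$
\bar{\mathsf j}(t)=\int_k\frac{k}{|k|^2}\operatorname{Im}\big(\tilde q^T\Sigma_t(k)q\big). \tag{2.3}
$$

**Theorem 2.1** (Nonlinear response of a dilute electrolyte). *Consider a sequence of systems (1.1), with parameters $(g_n,L_n)$, satisfying Assumptions A1–A4 below. For every $T<\infty$,*

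$$
\lim_{n\to\infty}\int_0^T\Big|\frac{\sigma_0F(t)-J(t)}{g}-\bar{\mathsf j}(t)\Big|\,dt=0. \tag{2.4}
$$

*Moreover, at each time $t$, the field $Y$ converges in law to $\gamma_t$ in $H^{-3}_{\rm loc}(\mathbb R^3)$, and the free energy per volume $\mathsf f(t)$ in (3.2) converges to $\bar{\mathsf f}(t)$ in (3.6).*

**Corollary 2.2** (The Onsager–Wilson law). *Suppose in addition that $F(t)=F$ for all large $t$. Let $\Sigma_\infty(k)$, $k\ne0$, be the stationary solution of the differential equation in (2.2), and let $\bar{\mathsf j}_\infty$ be the corresponding integral (2.3). Then*

$$
\lim_{T\to\infty}\lim_{n\to\infty}\int_T^{T+1}\Big|\frac{\sigma_0F-J(t)}g-\bar{\mathsf j}_\infty\Big|\,dt=0.
$$

*For two species with valences $\pm1$ and arbitrary diffusivities, $\bar{\mathsf j}_\infty=\frac{\sigma_0}{8\pi}W(|F|)F$.*

**Remark 2.3.** There is no upper bound on $L_n$. Thus (2.4) also holds with $\lim_{g\to0}\limsup_{L\to\infty}$ in place of $\lim_n$. Oscillating fields are allowed. One may also take $F=0$ on an initial interval, so that the screening clouds form before the field is applied.

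**Remark 2.4** (Scope). The long-time limit is taken last. We do not prove that it commutes with the dilute limit, and we obtain no convergence rate. The model has soft cores and no solvent flow, so the electrophoretic term of Wilson's theory is absent.

### 2.1. Structure of the paper

Section 3 contains the definitions and Section 4 outlines the argument. Section 5 proves the key inequality, from which Theorem 2.1 is deduced in Section 6. The estimates on the short-range interaction are in Section 7, and the convergence in law is in Section 8. Appendix A treats the Gaussian theory and proves Corollary 2.2. Sections 7 and 8 and Lemma A.1 do not use Sections 5 and 6.

## 3. Setting, Notation, and Assumptions

We suppress the index $n$ and always take $n$ large. Constants $C,c>0$ do not depend on $n$. We write $\hat f(k)=\int fe^{-\mathrm ik\cdot x}dx$, and $\mathcal S$ for the Schwartz space.

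### 3.1. The particle system

Let $G$ be the mean-zero Green function of $-\Delta$ on $\Lambda$, and let $G_\infty=1/(4\pi|x|)$. Given a charge profile $\chi$ and core potentials $w_{\alpha\beta}$, put $\chi_g=g^{-3}\chi(\cdot/g)$ and

$$
H=\sum_{i<j}\Big[gz_iz_j(G*\chi_g*\chi_g)(x_i-x_j)+w_{ij}\Big(\frac{x_i-x_j}g\Big)\Big]. \tag{3.1}
$$

Here $w_{ij}=w_{\alpha\beta}$ for $i\in\alpha$ and $j\in\beta$.

The law of $X(t)$ has a smooth positive density $p$. It is invariant under translations and under permutations within a species. Define

$$
\xi_i=\nabla_i\log p+\nabla_iH,\qquad \langle a\rangle=\frac1{|\Lambda|}\mathbb E\sum_ia_i .
$$

The entropy, free energy, dissipation and current correction per unit volume are

$$
\mathsf s=\frac{\mathbb E\log(|\Lambda|^Np)}{|\Lambda|},\qquad
\mathsf f=\mathsf s+\frac{\mathbb EH}{|\Lambda|},\qquad
\mathsf d=\langle D|\xi|^2\rangle,\qquad
\mathsf j=\langle Dz\xi\rangle, \tag{3.2}
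$$

where $N$ is the number of ions. The Fokker–Planck equation reads, for smooth observables $\mathcal O$,

$$
\frac d{dt}\mathbb E\,\mathcal O=\mathbb E\sum_iD_i(z_iF-\xi_i)\cdot\nabla_i\mathcal O. \tag{3.3}
$$

Together with $\mathbb E\xi_i=\mathbb E\nabla_iH$, it gives

$$
\mathsf f'=-\mathsf d+F\cdot\mathsf j,\qquad J=\sigma_0F-g\,\mathsf j. \tag{3.4}
$$

We extend configurations periodically to $\mathbb R^3$, or equivalently periodise test functions. Translation invariance gives $\mathbb E\sum_i\varphi(x_i)a_i=\langle a\rangle\int\varphi$ for translation invariant $a_i$.

The normalised charge field is $\rho=q\cdot Y=\sqrt g\sum_iz_i\delta_{x_i}$. We also use the identity

$$
\frac g{c_\alpha}\sum_{i\in\alpha}\delta_{x_i}=1+\sqrt{\frac g{c_\alpha}}\,Y_\alpha . \tag{3.5}
$$

Finally, $\pi$ denotes the law of independent Poisson processes with intensities $c_\alpha/g$.

### 3.2. The Gaussian quantities

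Let $M=1+qq^T/|k|^2$ and $\mathfrak h(S)=\operatorname{tr}(S-1)-\log\det S\ge0$. Define

$$
\begin{aligned}
\bar{\mathsf s}&=\frac12\int_k\mathfrak h(\Sigma),\qquad
\bar{\mathsf f}=\bar{\mathsf s}+\frac12\int_k\frac{q^T(\Sigma-1)q}{|k|^2},\\
\bar{\mathsf d}&=\int_k|k|^2\operatorname{tr}\big[D(M-\Sigma^{-1})\Sigma(M-\Sigma^{-1})\big].
\end{aligned} \tag{3.6}
$$

Lemma A.1 shows that these integrals converge for $t>0$, and that

$$
\bar{\mathsf f}'=-\bar{\mathsf d}+F\cdot\bar{\mathsf j},\qquad\bar{\mathsf f}(0)=0. \tag{3.7}
$$

### 3.3. Splitting the interaction

Let $r\in(0,1/4)$ be small. It is fixed after Lemma 7.2, independently of $n$. Choose a smooth radial probability density $\vartheta$ supported in $B_{r/4}$, and set

$$
\theta=\vartheta*\chi_g,\qquad v=G_\infty-G_\infty*\vartheta*\vartheta,\qquad
V^s=v*\chi_g*\chi_g,\qquad V^l=G*\theta*\theta .
$$

By Newton's theorem, $V^s$ is nonnegative and supported in $B_r$. Moreover, $\hat V^s\ge0$, $V^s\to v$ in $L^2$, and

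$$
\frac c{|x|+g}-C_r\le V^s(x)\le\frac C{|x|+g},\qquad \Delta V^s\le\theta*\theta, \tag{3.8}
$$

with $c,C$ independent of $r$.

The kernel $V^s+V^l$ differs from the one in (3.1) by a constant. By neutrality, this changes $H$ by a bounded additive constant, which we ignore. With

$$
\Phi_i=\sum_{j\ne i}\Big[gz_iz_jV^s(x_i-x_j)+w_{ij}\Big(\frac{x_i-x_j}g\Big)\Big],\qquad
\mathcal E=\nabla G*\theta*\rho,
$$

and $K_i=\sqrt g\,z_i(\theta*\mathcal E)(x_i)$, we have

$$
H=\frac12\sum_i\Phi_i+\frac12\int_\Lambda\big(|\mathcal E|^2-V^l(0)\big),\qquad
\nabla_iH=\nabla_i\Phi_i+K_i. \tag{3.9}
$$

**Definition 3.1** (Crowded ions). Ion $i$ is *crowded* if, for some $\ell\in(0,2r]$,

$$
g\,\#\{j\ne i:|x_j-x_i|\le\ell\}\ge\ell^{4/3}.
$$

Otherwise it is *regular*. We denote the two indicators by $1_{\rm cr}$ and $1_{\rm reg}$.

Let $\mathcal C_i$ be the set of crowded ions of the configuration with ion $i$ deleted. This set does not depend on $x_i$, and its members are also crowded in the full configuration. Fix a smooth $\tau:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Set

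$$
P_i=g\sum_{j\in\mathcal C_i}V^s(x_i-x_j),\qquad \Theta_i=e^{\Phi_i}\tau(P_i),
$$

and

$$
U=\theta*(\tilde q\cdot Y)+\sqrt g\sum_iD_iz_i^2(\Theta_i-1)\,\theta(\cdot-x_i). \tag{3.10}
$$

One local random variable will dominate all local errors. Let $Q=[0,1)^3$, and let $N^{\rm cr}$ be the number of crowded ions in $Q$. Fix $\zeta\in C_c^\infty((0,1)^3)$ with $0\le\zeta\le2$ and $\int\zeta=1$. With $\Psi(y)=\min\{y^2,g^{-1/2}|y|\}$, define

$$
\mathcal X=N^{\rm cr}+\Big|\sum_{i\ \rm reg}\zeta(x_i)\Phi_i\Big|+\sum_{i\ {\rm reg},\,x_i\in Q}\Phi_i^2
+\varepsilon_0\sum_\alpha\int_Q\Psi(\theta*Y_\alpha). \tag{3.11}
$$

The constant $\varepsilon_0>0$ is fixed together with $r$. The translate $\mathcal X_y$, $y\in\mathbb Z^3$, depends only on ions within distance $2r$ of $Q+y$.

### 3.4. Assumptions

**Assumption A1** (Composition). The numbers $c_\alpha,D_\alpha>0$ and $z_\alpha\in\mathbb R$ are fixed, with $\sum c_\alpha z_\alpha=0$ and $\sum c_\alpha z_\alpha^2=1$. There are exactly $c_\alpha L^3/g\in\mathbb N$ ions of species $\alpha$.

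**Assumption A2** (Ions). The function $\chi\in C_c^\infty(\mathbb R^3)$ is a fixed radial probability density. The functions $w_{\alpha\beta}=w_{\beta\alpha}\in C_c^\infty(\mathbb R^3)$ are fixed, even and nonnegative.

**Assumption A3** (Field and initial law). The field $F:[0,\infty)\to\mathbb R^3$ is fixed, bounded and piecewise continuous. The initial positions are independent and uniform on $\Lambda$.

**Assumption A4** (Scaling). We have $g_n\to0$ and $L_n^3/\log(1/g_n)\to\infty$.

The second condition in A1 expresses the choice of the Debye length as unit. It gives $|q|=1$.

## 4. Strategy of the proof of Theorem 2.1: an informal view

### 4.1. Comparing two balance laws

The balance (3.4) yields a bound on the entropy per unit volume. This is enough to prove that $Y$ converges in law. It does not identify $\mathsf j$. For example, bounded entropy allows a fraction $g$ of the unit cubes to have a macroscopically wrong density, and these cubes can contribute to $\mathsf j$ at order one. Very short and very long wavelengths could also contribute without affecting the limit law.

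Each such contribution raises $\mathsf f$ or $\mathsf d$ above its Gaussian value. We prove that, in the limit,

$$
|\mathsf j-\bar{\mathsf j}|\le\eta(\mathsf d-\bar{\mathsf d})+C_\eta(\mathsf f-\bar{\mathsf f})\qquad\text{for every }\eta>0.
$$

Subtracting (3.7) from (3.4) then gives a Gronwall inequality for $\mathsf f-\bar{\mathsf f}$, which vanishes initially.

### 4.2. Technical challenges

**4.2.1. The singular force.** The force between two ions can be of order $1/g$. Since $\nabla_i(pe^{\Phi_i})=pe^{\Phi_i}(\xi_i-K_i)$, integration by parts with the weight $e^{\Phi_i}$ removes its short-range part exactly. We then only need to estimate the short-range potential, whose kernel is square integrable.

**4.2.2. Dense clusters.** The weight $e^{\Phi_i}$ is unbounded near dense clusters, so we replace it by $\Theta_i$. The cutoff produces the gradient of $P_i$. This function is almost superharmonic, and a Hardy inequality bounds its gradient by the dissipation near crowded ions. Such ions are rare, so only the excess dissipation enters.

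## 5. The key step: bounding the error in the current

Fix $t>0$. By Proposition 8.2, $\mathsf f$ is bounded and $Y$ converges in law to $\gamma=\gamma_t$. We write $\bar{\mathbb E}$ for expectation under $\gamma$.

**Theorem 5.1** (Defect inequality). *We have $\liminf\mathsf f\ge\bar{\mathsf f}$. For each $\eta>0$ there is $C_\eta$, independent of $t$, such that*

$$
\limsup|\mathsf j-\bar{\mathsf j}|\le\eta\lim(\mathsf d-\bar{\mathsf d})+C_\eta\lim(\mathsf f-\bar{\mathsf f}) \tag{5.1}
$$

*along every subsequence for which $\mathsf d$ and $\mathsf f$ have finite limits.*

In the proof we may pass to further subsequences. We therefore assume that the bounded numerical sequences below converge.

### 5.1. Measuring defects

By Lemma 7.3, $\mathbb E\mathcal X$ is bounded. Its lack of uniform integrability is measured by

$$
\delta=\lim_{\mathbb N\ni u\to\infty}\lim_n\mathbb E(\mathcal X-u)_+ .
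$$

Suppose that $\mathcal Z\to\bar{\mathcal Z}$ in law and $|\mathcal Z|\le b\sum_{y\in S}\mathcal X_y$ for a finite set $S$. Then

$$
\limsup|\mathbb E\mathcal Z-\bar{\mathbb E}\bar{\mathcal Z}|\le b|S|\delta. \tag{5.2}
$$

Indeed, truncating $\mathcal Z$ at height $b|S|u$ changes it by at most $b\sum_y(\mathcal X_y-u)_+$.

We also need weak convergence in $L^2$. A *probe* is a field

$$
\beta=\Delta h*\mathsf t,\qquad \mathsf t=\epsilon^{-1}\sin(\epsilon\,\psi*Y),
$$

where $\epsilon>0$, $h\in C_c^\infty(\mathbb R^3)$, $\psi\in C_c^\infty(\mathbb R^3;\mathbb R^m)$, and $\psi*Y=\sum_\alpha\psi_\alpha*Y_\alpha$. Probes and their spatial derivatives are bounded continuous functions of $Y$.

Since $\Sigma$ is bounded, the *linear field* $f*Y$ is defined in $L^2(\gamma)$ for every $f\in L^2(\mathbb R^3;\mathbb R^m)$. It is an $L^2(\gamma)$-limit of probes, because the functions $\Delta h*\psi$ are dense in $L^2$.

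We use two kinds of scalar product:

- For stationary fields, $(a,a')=\mathbb E[a(0)a'(0)]$.
- For families indexed by the ions of species $\alpha$, $(a,a')=|\Lambda|^{-1}\mathbb E\sum_{i\in\alpha}a_ia_i'$. A probe is identified with the family $\beta_i=\sqrt{g/c_\alpha}\,\beta(x_i)$.

In both cases $(\beta,\beta')\to\bar{\mathbb E}[\beta\beta']$. In the second case this follows by localising with $\zeta$ and using (3.5) and Lemma 7.3(b).

For a norm-bounded sequence $a$ and a linear field $\bar a$, we write $a\rightharpoonup\bar a$ if $(a,\beta)\to\bar{\mathbb E}[\bar a\beta]$ for every probe. We then set

$$
\operatorname{def}a=\lim\|a\|^2-\bar{\mathbb E}\bar a^2 .
$$

Vectors are treated componentwise. Expanding the square gives

$$
\lim\|a-\beta\|^2=\operatorname{def}a+\bar{\mathbb E}(\bar a-\beta)^2.
$$

Approximating the weak limits by probes, we conclude that $\operatorname{def}a\ge0$ and

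$$
\limsup\big|(a,a')-\bar{\mathbb E}[\bar a\bar a']\big|\le(\operatorname{def}a\cdot\operatorname{def}a')^{1/2}. \tag{5.3}
$$

In the same way, if $\omega$ is an indicator such that $\|\omega\beta\|\to0$ for every probe, then

$$
\limsup\|\omega a\|^2\le\operatorname{def}a. \tag{5.4}
$$

### 5.2. Identifying the weak limits

**Lemma 5.2.** *The following weak limits hold.*

(a) *$\mathcal E\rightharpoonup\nabla G_\infty*\vartheta*\rho$.*

(b) *We have*

$$
(\Theta_i-1)_{i\in\alpha}\rightharpoonup q_\alpha v*\rho,\qquad
U\rightharpoonup\vartheta*\big(\tilde q\cdot Y+(\tilde q\cdot q)\,v*\rho\big),
$$

*and both defects are at most $C\delta$.*

(c) *If $\mathsf d$ is bounded, then $(\xi_i)_{i\in\alpha}\rightharpoonup\bar\xi_\alpha:=\nabla\big((M-\Sigma^{-1})Y\big)_\alpha$, where the matrices act as Fourier multipliers.*

*Proof.* The stated limits are linear fields; for (c) this follows from Lemma A.1.

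(a) For a unit vector $e$, translation invariance and $\Delta\mathcal E=-\nabla\theta*\rho$ give

$$
(e\cdot\mathcal E,\beta)=\mathbb E\big[\mathsf t(0)\,\rho(\theta*\partial_eh)\big].
$$

This converges to its Gaussian counterpart by the uniform integrability in Lemma 7.3(b).

(b) The required norms and scalar products are the expectations of

$$
\sum_{i\in\alpha}\zeta(x_i)(\Theta_i-1)^2,\qquad \int\zeta U^2,\qquad
\sum_{i\in\alpha}\zeta(x_i)(\Theta_i-1)\beta_i,\qquad\int\zeta U\beta .
$$

In each variable, replace $\Theta_i-1$ by $\sqrt g\,z_i(v_\epsilon*\rho)(x_i)$. By Lemma 7.3(c) and Cauchy–Schwarz, the error vanishes in probability as $n\to\infty$ and then $\epsilon\to0$.

The modified variables converge in law, by (3.5) and the convergence of $Y$. Letting $\epsilon\to0$, we find that the original ones converge in law to $\int\zeta\bar a^2$ or $\int\zeta\bar a\beta$, where $\bar a$ is the stated limit.

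By (7.2) and (7.9), the last two variables are uniformly integrable. The first two are bounded by $C\sum_{|y|_\infty\le1}\mathcal X_y$, so (5.2) bounds their defects.

(c) In the notation of Lemma 8.1,

$$
(e\cdot\xi,\beta)=\mathbb E[\mathsf t(0)\,\Xi_\alpha(\varphi)],\qquad \varphi=e\Delta h,\qquad \nabla\cdot\varphi=\Delta\partial_eh.
$$

The variable $\mathsf t(0)$ is a linear combination of exponentials $\mathsf e=e^{\mathrm iY(\psi')}$. By Lemmas 8.1 and 7.3(b),

$$
\mathbb E[\mathsf e\,\Xi_\alpha(\varphi)]\to
-\bar{\mathbb E}\big[\mathsf e\,(MY)_\alpha(\nabla\cdot\varphi)\big]-\mathrm i\,\bar{\mathbb E}[\mathsf e]\int\varphi\cdot\nabla\psi'_\alpha .
$$

Gaussian integration by parts identifies the last term, including its sign, with $\bar{\mathbb E}[\mathsf e\,(\Sigma^{-1}Y)_\alpha(\nabla\cdot\varphi)]$. The limit is therefore $\bar{\mathbb E}[\mathsf e\int\varphi\cdot\bar\xi_\alpha]$. ∎

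### 5.3. The excess free energy

Let $C_*\ge1$ be the constant of Lemma 7.1(b).

**Lemma 5.3.** *We have $\lim\mathsf f\ge\bar{\mathsf f}+C_*\delta+\frac12\operatorname{def}\mathcal E$.*

*Proof.* **Step 1: The entropy.** We show that $\lim\mathsf s\ge\bar{\mathsf s}+2C_*\delta$. Let $Q_R=[0,R)^3$ with $R\in\mathbb N$, and consider the finite family

$$
\hat Y_k=R^{-3/2}\,Y\big(1_{Q_R}e^{-\mathrm ik\cdot x}\big)\in\mathbb C^m,\qquad
k\in\tfrac{2\pi}R\mathbb Z^3,\quad |k|\le k_0 .
$$

These are the coordinates of a real random vector in a unitary basis. Under $\pi$, this vector converges to a standard Gaussian, with law $\nu_0$.

Under the particle law it converges to its law $\nu$ under $\gamma$. To see this, approximate the test functions in $L^2$ by smooth ones and use Lemma 7.3(a). The covariance of $\nu$ has diagonal blocks

$$
\Sigma^R(k)=R^{-3}\int_{k'}|\hat 1_{Q_R}(k-k')|^2\,\Sigma(k').
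$$

The determinant of a positive matrix is at most the product of the determinants of its diagonal blocks. Hence

$$
\operatorname{Ent}(\nu|\nu_0)\ge\frac12\sum_k\mathfrak h(\Sigma^R(k)).
$$

Put $\mathcal Z_u=2C_*\sum_{y\in\mathbb Z^3\cap Q_R}(\mathcal X_y-u)_+$. Under $\pi$, the $\mathcal X_y$ in each of the eight classes modulo $2\mathbb Z^3$ are independent. Hölder's inequality and (7.3) give $\mathbb E_\pi e^{2\mathcal Z_u}\le C_R$. Also $\pi(\mathcal Z_u\ne0)\le C_R/u$. Thus $\mathbb E_\pi(e^{\mathcal Z_u}-1)\to0$ as $u\to\infty$, uniformly in $n$.

Let $\mathcal O$ be a bounded continuous function of $\hat Y$. The entropy inequality and (7.4), applied in a cube of side $R+1$, give

$$
(R+1)^3\mathsf s+o(1)\ge\mathbb E[\mathcal O+\mathcal Z_u]-\log\mathbb E_\pi e^{\mathcal O+\mathcal Z_u}.
$$

Let $n\to\infty$, then $u\to\infty$, and take the supremum over $\mathcal O$. We obtain

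$$
(R+1)^3\lim\mathsf s\ge\frac12\sum_k\mathfrak h(\Sigma^R(k))+2C_*R^3\delta.
$$

Since $\Sigma$ is bounded and continuous, $\Sigma^R\to\Sigma$ locally uniformly. Divide by $R^3$, and let first $R$ and then $k_0$ tend to infinity.

**Step 2: The short-range energy.** By Lemma 7.1(b),

$$
\tfrac12\langle\Phi\rangle\ge\mathbb E\mathcal Z,\qquad
\mathcal Z=\tfrac12\sum_{i\ \rm reg}\zeta(x_i)\Phi_i-C_*N^{\rm cr},\qquad |\mathcal Z|\le C_*\mathcal X.
$$

By Lemma 7.3(a) and (c), $\mathcal Z$ is approximated in probability by

$$
\mathcal Z^\epsilon=\tfrac12\big[\rho(\zeta\,v_\epsilon*\rho)-v_\epsilon(0)\big],
$$

which is a continuous function of $Y$. Under $\gamma$ its mean is $\frac12\int_k\hat v_\epsilon\,q^T(\Sigma-1)q$. Since $\Sigma$ is bounded, Wick's formula gives

$$
\operatorname{Var}_\gamma(\mathcal Z^\epsilon-\mathcal Z^{\epsilon'})\le C\|v_\epsilon-v_{\epsilon'}\|_2^2.
$$

As $\Sigma-1\in L^2$, the $\mathcal Z^\epsilon$ converge in $L^2(\gamma)$, and $\mathcal Z$ converges in law to their limit. Now (5.2) yields

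$$
\liminf\tfrac12\langle\Phi\rangle\ge\frac12\int_k\hat v\,q^T(\Sigma-1)q-C_*\delta.
$$

**Step 3: The long-range energy.** We have $V^l(0)\to\int_k\hat\vartheta^2/|k|^2$. By Lemma 5.2(a),

$$
\lim\tfrac12\big(\mathbb E|\mathcal E|^2-V^l(0)\big)
=\frac12\int_k\frac{\hat\vartheta^2}{|k|^2}q^T(\Sigma-1)q+\tfrac12\operatorname{def}\mathcal E.
$$

Add the three estimates, using (3.9) and $\hat v+\hat\vartheta^2/|k|^2=1/|k|^2$. ∎

### 5.4. Proof of Theorem 5.1

The first assertion follows from Lemma 5.3. For the second, Lemma 5.2(c) gives

$$
\lim(\mathsf d-\bar{\mathsf d})=\sum_\alpha D_\alpha\operatorname{def}(\xi_i)_{i\in\alpha}=:\delta'\ge0.
$$

We use the identity of Lemma 7.5,

$$
\mathsf j=\langle Dz(1-\Theta)\xi\rangle+\mathbb E[U\mathcal E]-\langle Dz\mathcal R\rangle .
$$

By (5.3), the first two terms differ from their Gaussian values by at most $C\sqrt{\delta\delta'}$ and $C\sqrt{\delta\operatorname{def}\mathcal E}$ in the limit. These values are

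$$
-\int_k\mathrm ik\,\hat v\;\tilde q^T(M\Sigma-1)q=\int_kk\,\hat v\operatorname{Im}(\tilde q^T\Sigma q)
$$

and

$$
\int_k\mathrm ik\frac{\hat\vartheta^2}{|k|^2}\;q^T\Sigma\big(\tilde q+(\tilde q\cdot q)\hat v\,q\big)
=\int_kk\frac{\hat\vartheta^2}{|k|^2}\operatorname{Im}(\tilde q^T\Sigma q).
$$

Here we used $\Sigma(-k)=\overline{\Sigma(k)}$ and the fact that $q^T\Sigma q$ is real. The two values add up to $\bar{\mathsf j}$.

For the last term we apply (7.7). A fixed ball contains a crowded ion with probability tending to zero. Together with Lemma 7.1(c), this gives $g\langle\omega\rangle\to0$ and $\mathbb P(\Omega)\to0$. Thus (5.4) applies to both indicators in (7.7). Also, $\limsup\mathbb EN^{\rm cr}\le\delta$ by (5.2). Hence

$$
\limsup\langle|\mathcal R|\rangle\le C\eta(\delta'+\operatorname{def}\mathcal E)+C_\eta\delta .
$$

Young's inequality and Lemma 5.3 give (5.1), after renaming $\eta$. The constants in these defect bounds come from the pointwise estimates of Section 7 and do not depend on $t$. ∎

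## 6. Proof of Theorem 2.1

The convergence in law is Proposition 8.2. Let $b=1+\|F\|_\infty$ and $C_1=bC_{1/b}$, with $C_\eta$ from Theorem 5.1. Define

$$
e_n(t)=\Big[b|\mathsf j-\bar{\mathsf j}|-(\mathsf d-\bar{\mathsf d})-C_1(\mathsf f-\bar{\mathsf f})\Big]_+ .
$$

**Step 1: The error $e_n$ vanishes in $L^1(0,T)$.** By (7.10), Proposition 8.2 and Lemma A.1,

$$
e_n(t)\le\big[C(1+t^{-1/2})-\tfrac12\mathsf d(t)\big]_+ .
$$

Fix $t>0$. Along a subsequence with $\mathsf d(t)\to\infty$, this bound gives $e_n(t)\to0$. Along a subsequence where $\mathsf d(t)$ and $\mathsf f(t)$ have finite limits, Theorem 5.1 gives the same conclusion. Hence $e_n\to0$ pointwise, and dominated convergence applies.

**Step 2: Gronwall's inequality.** Subtracting (3.7) from (3.4), we get

$$
(\mathsf f-\bar{\mathsf f})'+|\mathsf j-\bar{\mathsf j}|\le C_1(\mathsf f-\bar{\mathsf f})+e_n .
$$

Therefore, for $t\le T$,

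$$
e^{-C_1t}(\mathsf f-\bar{\mathsf f})(t)+\int_0^te^{-C_1s}|\mathsf j-\bar{\mathsf j}|\,ds\le\mathsf f(0)+\int_0^Te_n\,ds .
$$

The right-hand side tends to zero, since $\mathsf f(0)\to0$ by Proposition 8.2. Both terms on the left have nonnegative lower limit, so both tend to zero. As $J=\sigma_0F-g\mathsf j$, the theorem follows. ∎

## 7. Estimates for the short-range interaction

In this section, $p$ may be any smooth positive density with the symmetries of Section 3.1.

### 7.1. Deterministic bounds

Let $a_{ij}=gV^s(x_i-x_j)$ if $i$ is regular and $j\ne i$. Set $a_{ij}=0$ otherwise.

**Lemma 7.1.** *For small $r$ and large $n$, the following hold. The constants in (a) and (b) do not depend on $r$.*

(a) *All row and column sums of $(a_{ij})$ are at most $Cr^{1/3}$. For regular $i$, we have $\Phi_i=z_i\sum_ja_{ij}z_j$.*

(b) *There is $C_*\ge1$ with $\frac12\sum_{j\ \rm crowded}\Phi_j\ge-C_*\#\{\text{crowded ions}\}$.*

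(c) *Regular ions have $P_i<1$. If $P_i<3$, then $|\Phi_i|\le C$. A unit cube contains at most $C/g$ ions with $P_i<3$.*

*Proof.* For any $x$ and $\ell\le r$,

$$
\#\{\text{regular ions in }B(x,\ell)\}\le1+(2\ell)^{4/3}/g. \tag{7.1}
$$

This follows by applying Definition 3.1, with radius $2\ell$, to one of these ions.

(a) A regular ion is at distance more than $g^{3/4}$ from every other ion. Its core interactions therefore vanish. In a row or column, nonzero entries correspond to distances larger than $g^{3/4}$. At most $C\ell^{4/3}/g$ of them correspond to distances at most $\ell$, by Definition 3.1 or (7.1). Using (3.8) and summing over dyadic $\ell\le r$ gives $C\sum_\ell\ell^{1/3}\le Cr^{1/3}$.

(b) The interaction of a crowded ion with all regular ions is bounded by (a). For the interactions among crowded ions, use $w\ge0$, $\hat V^s\ge0$ and $gV^s(0)\le C$.

(c) For regular $i$, we have $P_i\le\sum_ja_{ij}<1$. For arbitrary $i$, apply (7.1) to the configuration with $i$ deleted. Summation over dyadic $\ell\in[g,r]$ gives

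$$
g\sum_{j\ne i}V^s(x_i-x_j)\le C+P_i .
$$

By (3.8), $w_{\alpha\beta}(x/g)\le CgV^s(x)$, and $V^s\ge1$ on a ball $B_{r'}$ with $r'>0$ independent of $n$. So $P_i<3$ implies that $|\Phi_i|\le C$ and that $B(x_i,r')$ contains at most $C/g$ ions. Covering a unit cube by balls of radius $r'/2$ finishes the proof. ∎

In particular, $\Theta_i\le C1_{P_i<3}$, and $|\Theta_i-1|\le C|\Phi_i|$ for regular $i$. Treating regular and crowded ions separately, we obtain

$$
\sum_{x_i\in Q}(\Theta_i-1)^2\le C\mathcal X,\qquad
\sqrt g\sum_{x_i\in Q}|\Theta_i-1|\le C\big(\sqrt{\mathcal X}+\sqrt g\,\mathcal X\big). \tag{7.2}
$$

### 7.2. Exponential moments under the Poisson law

We use two standard results.

The Mecke formula [15] states that, for a Poisson process of intensity $\varrho$, the expected sum of a function $f\ge0$ over $l$-tuples of distinct points is $\varrho^l\int f$.

The Hanson–Wright inequality [20] states that, for a vector $z$ of independent, centred, uniformly bounded variables and any matrix $S$,

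$$
\mathbb P\big(|z^TSz-\mathbb Ez^TSz|>u\big)\le2\exp\Big(-c\min\Big\{\frac{u^2}{\|S\|_{\rm HS}^2},\frac u{\|S\|}\Big\}\Big).
$$

Integration in $u$ gives $\mathbb Ee^{\lambda|z^TSz-\mathbb Ez^TSz|}\le C\exp(C\lambda^2\|S\|_{\rm HS}^2)$ whenever $\lambda\|S\|\le c/2$.

**Lemma 7.2.** *For every $\lambda>0$ and all sufficiently small $r$, there is $\varepsilon_0>0$ such that $\mathbb E_\pi e^{\lambda\mathcal X}\le C$. Moreover, $\pi(N^{\rm cr}>0)\to0$.*

*Proof.* By Hölder's inequality it suffices to treat the terms of (3.11) separately, for arbitrary $\lambda$. Let $\varrho=\sum c_\alpha/g$.

**Step 1: Crowded ions.** Put $\ell_l=\min\{(gl)^{3/4},2r\}$. For each crowded ion $j$ in $Q$, take the largest $l\ge1$ such that the closed ball $B(x_j,\ell_l)$ contains at least $l$ other ions. Such an $l$ exists by Definition 3.1. By maximality, the ball contains exactly $l$ other ions.

By Besicovitch's covering theorem, the crowded ions in $Q$ are covered by at most $b_0$ families of disjoint such balls, where $b_0$ is an absolute constant. One family therefore contains at least $N^{\rm cr}/b_0$ ions.

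Call a *cluster* an ion $j$ in $Q$ together with a set of $l\ge1$ other ions in $B(x_j,\ell_l)$. Give it the weight $e^{\lambda b_0(l+1)}$. Then $e^{\lambda N^{\rm cr}}$ is at most the sum, over all families of clusters with no common ion, of the product of the weights. The Mecke formula gives

$$
\log\mathbb E_\pi e^{\lambda N^{\rm cr}}\le\sum_{l\ge1}e^{\lambda b_0(l+1)}\varrho\,\frac{(\varrho|B_{\ell_l}|)^l}{l!}
\le\frac{C_\lambda}g\sum_{l\ge1}\big(C_\lambda\ell_l^{5/3}\big)^l .
$$

In the last step we used $l!\ge(l/e)^l$ and $gl\ge\ell_l^{4/3}$. For small $r$, we have $C_\lambda\ell_l^{5/3}\le1/2$. Also $\ell_l^{5/3}\le(gl)^{5/4}$. The right-hand side is thus at most

$$
C_\lambda g^{-1}\sum_l2^{-l}(gl)^{5/4}\le C_\lambda g^{1/4}.
$$

This also proves that $\pi(N^{\rm cr}>0)\to0$.

**Step 2: The terms containing $\Phi_i$.** Condition on the positions of the ions, but not on their species. This determines $(a_{ij})$. The valences remain independent, and they are centred by A1.

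Let $a^Q$ be the matrix $(a_{ij})$ with all rows outside $Q$ set to zero. By Lemma 7.1(a) and Schur's test, $\|a^Q\|\le Cr^{1/3}$. We have

$$
\sum_{i\ \rm reg}\zeta(x_i)\Phi_i=z^T\operatorname{diag}(\zeta(x_i))\,a^Qz,\qquad
\sum_{i\ {\rm reg},\,x_i\in Q}\Phi_i^2\le C|a^Qz|^2 .
$$

The first form has mean zero, and the second has mean at most $C\|a^Q\|_{\rm HS}^2$. For small $r$, Hanson–Wright bounds both conditional exponential moments by $C\exp(C_\lambda\|a^Q\|_{\rm HS}^2)$.

To average this bound, colour the ions red or blue by independent fair coins, and put $f(x)=g^2\sum_{j\ \rm blue}V^s(x-x_j)^2$. Since $\sum_ja_{ij}^2\le1$,

$$
\|a^Q\|_{\rm HS}^2\le4\,\mathbb E_{\rm colours}\sum_{i\ {\rm red},\,x_i\in Q}\min\{1,f(x_i)\}.
$$

The two colours form independent Poisson processes. By Jensen's inequality and the Laplace functional of the red process,

$$
\mathbb E_\pi e^{C_\lambda\|a^Q\|_{\rm HS}^2}\le\mathbb E_\pi\exp\Big(\frac Cg\int_Qf\Big)\le\mathbb E_\pi e^{CgN'}\le C.
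$$

Here $N'$ counts the ions within distance $r$ of $Q$, and we used $\|V^s\|_2\le C$.

**Step 3: Density fluctuations.** For bounded $\psi$ with bounded support, Bernstein's inequality gives $\pi(|Y_\alpha(\psi)|>u)\le2e^{-c\Psi(u)}$. Hence $\mathbb E_\pi e^{c\Psi(Y_\alpha(\psi))/2}\le3$. Apply this to the translates of $\theta$, use Jensen's inequality on $Q$, and choose $\varepsilon_0$ small. ∎

Since $C_*$ does not depend on $r$, we can now fix $r$ and $\varepsilon_0$ so that

$$
\mathbb E_\pi e^{32C_*\mathcal X}\le C. \tag{7.3}
$$

### 7.3. Consequences of bounded free energy

Let $\mu$ be the law of the unlabelled configuration. Stirling's formula gives $\operatorname{Ent}(\mu|\pi)=|\Lambda|\mathsf s+O(\log N)$, and $\log N=o(|\Lambda|)$ by A4.

Entropy relative to $\pi$ is superadditive over disjoint sets. By translation invariance, the restrictions to any fixed cube $B$ therefore satisfy

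$$
\operatorname{Ent}(\mu_B|\pi_B)\le(1+o(1))|B|\,\mathsf s+o(1). \tag{7.4}
$$

Choose even functions $v_\epsilon\in C_c^\infty(B_1)$ with $\|v_\epsilon-v\|_2\le\epsilon$.

**Lemma 7.3.** *We have*

$$
\mathsf s+\mathbb E\mathcal X+\mathbb E|\mathcal E|^2\le C(\mathsf f+C). \tag{7.5}
$$

*If $\mathsf f$ is bounded, the following hold for every fixed cube $B$.*

(a) *Events $E$ determined by the ions in $B$ satisfy $\mathbb P(E)\le C_B/\log(1+1/\pi(E))$. In particular, $Y$ is tight in $H^{-3}_{\rm loc}$, and $B$ contains a crowded ion with probability tending to zero.*

(b) *For $\psi\in\mathcal S$, the variables $Y(\psi)$ are uniformly integrable, and $\mathbb E|Y(\psi)|$ is bounded by a Schwartz seminorm of $\psi$.*

(c) *As $n\to\infty$ and then $\epsilon\to0$, both*

$$
\sum_{x_i\in B}\big|\Theta_i-1-\sqrt g\,z_i(v_\epsilon*\rho)(x_i)\big|^2
\quad\text{and}\quad
\sum_{i\ \rm reg}\zeta(x_i)\Phi_i-\rho(\zeta\,v_\epsilon*\rho)+v_\epsilon(0)
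$$

*tend to zero in probability.*

*Proof.* The entropy inequality in a cube of side two, with (7.3) and (7.4), gives $32C_*\mathbb E\mathcal X\le9\mathsf s+C$. By (3.9) and Lemma 7.1(b),

$$
\mathsf f\ge\mathsf s-C_*\mathbb E\mathcal X+\tfrac12\mathbb E|\mathcal E|^2-C .
$$

These two bounds imply (7.5).

(a) The bound is the entropy inequality for events. Under $\pi$, the field $Y$ has bounded second moments in $H^{-2}_{\rm loc}$, so it is tight in $H^{-3}_{\rm loc}$. The bound transfers this fact, and the last assertion of Lemma 7.2, to $\mathbb P$.

(b) Step 3 of Lemma 7.2 and the entropy inequality give $\mathbb E\Psi(Y(\psi))\le C$ when $|\psi|\le1$ and $\psi$ is supported in a unit cube. Thus

$$
\mathbb E\big[|Y(\psi)|1_{|Y(\psi)|>u}\big]\le C(u^{-1}+\sqrt g).
$$

For $\psi\in\mathcal S$, sum over unit cubes.

(c) By (a), it suffices to work under $\pi$. We may assume that the ions in the sums are regular. Then $\Theta_i=e^{\Phi_i}$ and

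$$
\Phi_i=\Phi_i^\epsilon-gz_i^2v_\epsilon(0)+\Phi_i',
$$

where

$$
\Phi_i^\epsilon=\sqrt g\,z_i(v_\epsilon*\rho)(x_i),\qquad
\Phi_i'=gz_i\sum_{j\ne i}z_j(V^s-v_\epsilon)(x_i-x_j).
$$

Since the valences are independent and centred, the Mecke formula gives

$$
\mathbb E_\pi\sum_{x_i\in B}|\Phi_i'|^2+\mathbb E_\pi\Big|\sum_i\zeta(x_i)\Phi_i'\Big|^2\le C_B\|V^s-v_\epsilon\|_2^2 .
$$

The claim for the second variable follows, because $g\sum_i\zeta(x_i)z_i^2\to1$.

For the first, note that $\max_{x_i\in B}|\Phi_i^\epsilon|=O(\sqrt g)$ in probability. With probability tending to one, we thus have

$$
|e^{\Phi_i}-1-\Phi_i^\epsilon|\le C|\Phi_i-\Phi_i^\epsilon|+C|\Phi_i^\epsilon|^2 .
$$

Square this and sum over the $O(1/g)$ ions in $B$. ∎

### 7.4. Removing the singular force

Put $\mathcal R_i=e^{\Phi_i}\tau'(P_i)\nabla_iP_i$. Let $\omega_i$ be the indicator that $P_i<3$ and that some crowded ion lies within distance $r$ of $x_i$. Let $\Omega$ be the event that $B_1$ contains a crowded ion.

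**Lemma 7.4.** *For every smooth vector-valued function $b$ of the configuration,*

$$
\mathbb E[b\cdot\xi_i]=\mathbb E\big[(1-\Theta_i)\,b\cdot\xi_i+\Theta_i(b\cdot K_i-\nabla_i\cdot b)-b\cdot\mathcal R_i\big]. \tag{7.6}
$$

*For every $\eta>0$,*

$$
\langle|\mathcal R|\rangle\le\eta\langle\omega|\xi|^2\rangle+\eta\,\mathbb E\big[1_\Omega|\mathcal E(0)|^2\big]+C_\eta\mathbb EN^{\rm cr}. \tag{7.7}
$$

*Proof.* Since $\nabla_i(pe^{\Phi_i})=pe^{\Phi_i}(\xi_i-K_i)$, we have

$$
\mathbb E\big[e^{\Phi_i}b'\cdot(\xi_i-K_i)\big]=-\mathbb E\big[e^{\Phi_i}\nabla_i\cdot b'\big]
$$

for bounded measurable $b'$ that are uniformly Lipschitz in $x_i$. The function $P_i$ is smooth in $x_i$, because $\mathcal C_i$ does not depend on $x_i$. The choice $b'=\tau(P_i)b$ gives (7.6).

The choice $b'=(3-P_i)_+\nabla_iP_i$ gives

$$
\mathbb E\big[e^{\Phi_i}1_{P_i<3}|\nabla_iP_i|^2\big]
=\mathbb E\big[e^{\Phi_i}(3-P_i)_+\big(\nabla_iP_i\cdot(\xi_i-K_i)+\Delta_iP_i\big)\big].
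$$

On $\{P_i<3\}$, the weight $e^{\Phi_i}$ is bounded above and below, and $\nabla_iP_i=0$ unless $\omega_i=1$. By (3.8) and Lemma 7.1(c),

$$
\sum_i1_{P_i<3}(\Delta_iP_i)_+\le\sum_{j\ \rm crowded}g\sum_i1_{P_i<3}(\theta*\theta)(x_i-x_j)\le C\#\{\text{crowded ions}\}.
$$

Sum the identity over $i$ and absorb the gradient term. This yields

$$
\langle1_{P<3}|\nabla P|^2\rangle\le C\langle\omega(|\xi|^2+|K|^2)\rangle+C\,\mathbb EN^{\rm cr}.
$$

Jensen's inequality gives $|K_i|^2\le Cg(\theta*|\mathcal E|^2)(x_i)$. Another use of Lemma 7.1(c) therefore gives $\langle\omega|K|^2\rangle\le C\,\mathbb E[1_\Omega|\mathcal E(0)|^2]$.

Finally, $\mathcal R_i\ne0$ implies $1\le P_i\le2$, so ion $i$ is crowded. Hence $|\mathcal R_i|\le C1_{\rm cr}1_{P_i<3}|\nabla_iP_i|$, and Young's inequality proves (7.7). ∎

**Lemma 7.5** (Representation of the current). *We have*

$$
\mathsf j=\langle Dz(1-\Theta)\xi\rangle+\mathbb E[U\mathcal E]-\langle Dz\mathcal R\rangle \tag{7.8}
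$$

*and*

$$
\int_QU^2\le C\sum_{|y|_\infty\le1}\mathcal X_y . \tag{7.9}
$$

*Consequently, for every $\eta>0$,*

$$
|\mathsf j|\le\eta\,\mathsf d+C_\eta(\mathsf f+C). \tag{7.10}
$$

*Proof.* Definition (3.10) can be rewritten as

$$
U=\sqrt g\sum_iD_iz_i^2\Theta_i\,\theta(\cdot-x_i)-\sigma_0/\sqrt g .
$$

Since $\int_\Lambda\mathcal E=0$, this gives $\langle Dz\Theta K\rangle=\mathbb E[U\mathcal E]$. Thus (7.8) follows from (7.6) with constant $b$.

The same formula and Lemma 7.1(c) show that $|U|\le Cg^{-1/2}$. Hence $U^2\le C\Psi(U)$. Split the sum in (3.10) into regular and crowded ions, and use $\Psi(y+y')\le4\Psi(y)+4\Psi(y')$. Bound $\Psi(y)$ by $y^2$ for the regular part and by $g^{-1/2}|y|$ for the crowded part. Cauchy–Schwarz then gives

$$
U(x)^2\le C\sum_\alpha\Psi(\theta*Y_\alpha(x))+C\sum_{|x_i-x|\le r}\big(1_{\rm reg}\Phi_i^2+1_{\rm cr}\big),
$$

which proves (7.9). To obtain (7.10), apply Young's inequality in (7.8) and use (7.2), (7.5), (7.7) and (7.9). ∎

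## 8. Convergence in law of the fluctuations

For a vector field $\varphi$, write $\Xi_\alpha(\varphi)=\sqrt{g/c_\alpha}\sum_{i\in\alpha}\varphi(x_i)\cdot\xi_i$.

**Lemma 8.1** (Linearisation of the force). *Suppose that $\mathsf f$ is bounded. Let $\psi,\varphi,h$ be Schwartz functions with values in $\mathbb R^m,\mathbb R^3,\mathbb R$, respectively, such that $\nabla\cdot\varphi=\Delta h$. Put $\mathsf e=e^{\mathrm iY(\psi)}$. Then*

$$
\mathbb E[\mathsf e\,\Xi_\alpha(\varphi)]
=\mathbb E\Big[\mathsf e\Big(-Y_\alpha(\Delta h)+q_\alpha\rho(h)-\mathrm i\int\varphi\cdot\nabla\psi_\alpha\Big)\Big]+o(1)+O(\sqrt g\,\mathsf d).
$$

*The $o(1)$ term and the implicit constant are bounded in terms of $\sup\mathsf f$ and Schwartz seminorms.*

*Proof.* Apply (7.6) with $b=\sqrt{g/c_\alpha}\,\mathsf e\,\varphi(x_i)$, and sum over $i\in\alpha$. By (7.2), (7.5) and (7.7), the terms containing $(1-\Theta_i)\xi_i$ and $\mathcal R_i$ are $O(\sqrt g(1+\mathsf d))$.

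**Step 1: The divergence term.** The sum $\sum_i\Theta_i\nabla_i\cdot b$ equals $\mathsf e$ times

$$
Y_\alpha(\Delta h)+\sqrt{\frac g{c_\alpha}}\sum_{i\in\alpha}(\Theta_i-1)\Delta h(x_i)
+\mathrm i\frac g{c_\alpha}\sum_{i\in\alpha}\Theta_i\,\varphi(x_i)\cdot\nabla\psi_\alpha^L(x_i).
$$

Here $\psi^L$ is the periodisation of $\psi$. Its gradient is bounded and tends to $\nabla\psi$ locally uniformly. By (3.5) and (7.2), the last term converges in $L^1$ to $\mathrm i\int\varphi\cdot\nabla\psi_\alpha$.

In the middle term, ions outside a large ball make a uniformly small contribution in $L^1$, by (7.2). Inside the ball we use Lemma 7.3(c) and (3.5). By Lemma 7.3(b), we may then replace $v_\epsilon$ by $v$. The term therefore differs from

$$
q_\alpha\rho(v*\Delta h)=q_\alpha\rho(\vartheta*\vartheta*h-h)
$$

by an error tending to zero in probability. The error is uniformly integrable, by (7.2) and Lemma 7.3(b), so it also vanishes in $L^1$.

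**Step 2: The smooth force.** We have

$$
\sum_{i\in\alpha}\Theta_i\,b\cdot K_i=\mathsf e\,q_\alpha\int\mathcal E\cdot\varphi^\Theta,\qquad
\varphi^\Theta=\frac g{c_\alpha}\sum_{i\in\alpha}\Theta_i\,\varphi(x_i)\,\theta(\cdot-x_i).
$$

Lemma 7.1(c) gives $|\varphi^\Theta(x)|\le C\sup_{B(x,1)}|\varphi|$. By (3.5) and (7.2), $\varphi^\Theta(x)-\theta*\varphi(x)\to0$ in probability for each $x$.

Since $\mathbb E|\mathcal E|^2\le C$, Cauchy–Schwarz and dominated convergence allow us to replace $\varphi^\Theta$ by $\theta*\varphi$. By neutrality,

$$
\int\mathcal E\cdot(\theta*\varphi)=\rho(\theta*\theta*h).
$$

As $\theta\to\vartheta$, subtracting the result of Step 1 proves the formula. The $L^1$ bounds used above also give the last assertion. ∎

**Proposition 8.2.** *Under A1–A4, we have $\mathsf f(0)\to0$ and*

$$
\sup_{t\le T}|\mathsf f(t)|+\int_0^T\mathsf d\,dt\le C_T .
$$

*For each $t$, the field $Y$ converges in law to $\gamma_t$ in $H^{-3}_{\rm loc}$.*

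*Proof.* **Step 1: The a priori bound.** Initially $\mathsf s=0$. The Coulomb energy in (3.1) has mean zero, and the core energy per volume has mean $O(g^{-2}g^3)$. So $\mathsf f(0)\to0$.

By (3.4) and (7.10), $\mathsf f'+\frac12\mathsf d\le C(\mathsf f+C)$. Gronwall's inequality and (7.5) give the bound.

**Step 2: Backward evolution of the test function.** Given $\psi\in\mathcal S(\mathbb R^3;\mathbb R^m)$, solve

$$
\partial_s\psi_s+D\Delta\psi_s+DZ\,(F(s)\cdot\nabla)\psi_s-qq^TD\psi_s=0,\qquad\psi_t=\psi .
$$

In Fourier variables this is $\partial_s\hat\psi_s=A^*\hat\psi_s$. By (A.1), the solution is bounded in $\mathcal S$ for $s\in[0,t]$.

Let $\phi_n(s)=\mathbb Ee^{\mathrm iY_s(\psi_s)}$. Use (3.3), and apply Lemma 8.1 with $\varphi=\nabla\psi_{s,\alpha}$ and $h=\psi_{s,\alpha}$. The terms linear in $Y$ cancel, leaving

$$
\phi_n'(s)=-\phi_n(s)\sum_\alpha D_\alpha\|\nabla\psi_{s,\alpha}\|_2^2+\mathrm{Err}_n(s).
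$$

By Step 1 and dominated convergence, $\mathrm{Err}_n\to0$ in $L^1(0,t)$.

The central limit theorem for the independent initial positions gives $\phi_n(0)\to\exp(-\frac12\|\psi_0\|_2^2)$. By (2.2),

$$
\frac d{ds}\big(\hat\psi_s^*\Sigma_s\hat\psi_s\big)=2|k|^2\hat\psi_s^*D\hat\psi_s .
$$

Hence $\phi_n(t)\to\exp(-\frac12\int_k\hat\psi^*\Sigma_t\hat\psi)$. Tightness follows from Lemma 7.3(a). ∎

## Appendix A. The Gaussian theory

**Lemma A.1.** *The matrix $\Sigma_t(k)$ is positive definite, smooth in $k$, and bounded uniformly in $(t,k)$. It satisfies $\Sigma_t(-k)=\overline{\Sigma_t(k)}$ and*

$$
|\Sigma_t-M^{-1}|\le C|k|^{-2}e^{-c|k|^2t}+C|k|^{-3}\qquad(|k|\ge1).
$$

*On $(0,T]$, both $\Sigma^{-1}$ and $\bar{\mathsf f}$ are bounded, and*

$$
\int_k|k|^2|M-\Sigma^{-1}|^2+\bar{\mathsf d}+|\bar{\mathsf j}|\le C_T(1+t^{-1/2}).
$$

*The balance (3.7) holds.*

*Proof.* If $\dot y=-Ay$, then

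$$
\frac d{dt}\,y^*D^{-1}y=-2|k|^2|y|^2-2|q\cdot y|^2.
$$

The propagator $S_{t,s}(k)$ of this equation therefore satisfies

$$
|S_{t,s}(k)|\le Ce^{-c|k|^2(t-s)}. \tag{A.1}
$$

By Duhamel's formula, its $k$-derivatives grow at most polynomially on bounded time intervals. The formula

$$
\Sigma_t=S_{t,0}S_{t,0}^*+2|k|^2\int_0^tS_{t,s}DS_{t,s}^*\,ds
$$

gives positivity, smoothness, boundedness and the stated symmetry.

We have $M^{-1}=1-qq^T/(1+|k|^2)$. The difference $\Sigma'=\Sigma-M^{-1}$ solves

$$
\dot\Sigma'=-A\Sigma'-\Sigma'A^*-\mathrm i(F\cdot k)[DZ,M^{-1}].
$$

For $|k|\ge1$, its initial value is $O(|k|^{-2})$ and the source is $O(|k|^{-1})$. So (A.1) gives the claimed decay.

In particular, $\Sigma\to1$ uniformly as $|k|\to\infty$, and compactness bounds $\Sigma^{-1}$ for $t\le T$. All integrands in the statement are $O(|k|^{-2})$ near zero. At infinity, the integral bounds follow from

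$$
M-\Sigma^{-1}=M\Sigma'\Sigma^{-1},\qquad \operatorname{Im}(\tilde q^TM^{-1}q)=0,\qquad \Sigma-1=O(|k|^{-2}).
$$

Finally, put $\Gamma=M-\Sigma^{-1}$. Equation (2.2) reads

$$
\dot\Sigma=-|k|^2(D\Gamma\Sigma+\Sigma\Gamma D)-\mathrm i(F\cdot k)[DZ,\Sigma].
$$

The integrand of $\bar{\mathsf f}$ has time derivative

$$
\tfrac12\operatorname{tr}(\Gamma\dot\Sigma)
=-|k|^2\operatorname{tr}(D\Gamma\Sigma\Gamma)+\frac{F\cdot k}{|k|^2}\operatorname{Im}(\tilde q^T\Sigma q),
$$

because $\operatorname{tr}\big((1-\Sigma^{-1})[DZ,\Sigma]\big)=0$. Integration in $k$ and $t$ gives (3.7). ∎

*Proof of Corollary 2.2.* By (A.1), for $k\ne0$ the equation $A\Sigma+\Sigma A^*=2|k|^2D$ has a unique solution $\Sigma_\infty$, and $\Sigma_t\to\Sigma_\infty$. Lemma A.1 and dominated convergence give $\bar{\mathsf j}(t)\to\bar{\mathsf j}_\infty$. The first assertion now follows from Theorem 2.1.

For valences $\pm1$,

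$$
q=\frac{(1,-1)}{\sqrt2},\qquad \tilde q=\frac{(D_+,D_-)}{\sqrt2},\qquad\sigma_0=\frac{D_++D_-}2 .
$$

Look for $\Sigma_\infty=\begin{pmatrix}a&b\\ \bar b&a\end{pmatrix}$ with $a$ real. The diffusivities cancel, and the equations become

$$
(2|k|^2+1)a-\operatorname{Re}b=2|k|^2,\qquad(2|k|^2+1+2\mathrm iF\cdot k)\,b=a .
$$

Their solution has

$$
b=\frac{|k|^2(2|k|^2+1-2\mathrm iF\cdot k)}{2(2|k|^2+1)\big(|k|^4+|k|^2+(F\cdot k)^2\big)} .
$$

Since $\operatorname{Im}(\tilde q^T\Sigma_\infty q)=-\sigma_0\operatorname{Im}b$, we obtain

$$
\bar{\mathsf j}_\infty=\sigma_0\int_k\frac{k\,(F\cdot k)}{(2|k|^2+1)\big(|k|^4+|k|^2+(F\cdot k)^2\big)} .
$$

This is the integral evaluated in [8]. With $x=|F|$, polar coordinates give

$$
\bar{\mathsf j}_\infty=\frac{\sigma_0F}{2\pi^2}\int_0^1\!\!\int_0^\infty\frac{u^2s^2\,ds\,du}{(2s^2+1)(s^2+1+x^2u^2)}
=\frac{\sigma_0F}{8\pi}\int_0^1\frac{u^2\,du}{\sqrt{1+x^2u^2}+1/\sqrt2}.
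$$

Differentiating (1.3) gives $(x^3W)'=x^2/(\sqrt{1+x^2}+1/\sqrt2)$. The last integral is therefore $W(x)$. ∎
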